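# Fluctuations for pushed stochastic fronts in reaction-diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the small noise behaviour of pushed fronts in systems of reaction-diffusion equations with demographic noise of variance $1/N$. The number of components and the diffusivities are arbitrary. The dynamical hypothesis is spectral stability of the front, and no comparison principle or gradient structure is assumed.

The answer depends on the ratio $p$ of two decay rates at the leading edge, and on a coefficient $\kappa$ read from the adjoint zero mode. The position of the front converges to a Brownian motion with drift on the time scale $N$ if $p>2$, and on the time scale $N/\log N$ if $p=2$. If $p<2$ it converges, on the time scale $N^{p-1}$, to an explicit Lévy process whose jumps have the sign of $\kappa$.

The classification of pushed waves predicted by Birzu, Hallatschek and Korolev for one equation therefore holds for systems, but systems also have a further class. When $p<2$ and $\kappa<0$, the front jumps backwards, and at an exponentially distributed time its position escapes to $-\infty$. We give a two-species example.

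## 1 Introduction

### 1.1 Background

An invasion front is called pulled when its speed is set by the linearisation at the empty state, and pushed when the speed is set by the nonlinear dynamics in the bulk. Birzu, Hallatschek and Korolev [BHK] predicted that pushed fronts respond to demographic noise in two ways. At population density $N$, a *fully pushed* front should move by a distance of order one in a time of order $N$. A *semi-pushed* front should do so in a smaller power of $N$. Etheridge, Forien, Hughes and Penington [EFHP] proved the first statement for a scalar equation with Wright–Fisher noise.

Many invasions involve several interacting types, such as competing alleles, mutualists, or a host and its parasite. The scalar theory uses a gradient structure, a self-adjoint linearisation and a comparison principle, and a general system has none of these. This raises two questions. Does the classification hold for systems, and is it complete?

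We answer both for pushed fronts. The predicted time scales follow from spectral stability. However, a group of individuals born far ahead of the front can slow the front when the front reaches it. This cannot happen in a scalar equation, and it produces a new kind of limit.

### 1.2 Summary of the main result

Let $D$ be an $n\times n$ diagonal matrix with positive diagonal entries, and let $\mathcal K\subset[0,\infty)^n$ be a compact convex set containing $0$. In a frame moving at speed $c$, we consider

$$du=\big(Du''+cu'+f(u)\big)\,dt+N^{-1/2}q(u)^{1/2}\,d\mathcal W,\tag{1.1}$$

where $\mathcal W$ is a cylindrical Wiener process on $L^2(\mathbb R,\mathbb R^n)$. Our results apply to every continuous $\mathcal K$-valued mild solution, on any filtered probability space. Uniqueness in law is not needed.

**Assumption 1.1.** The map $f$ is $C^3$ with bounded derivatives, $f(0)=0$, and the off-diagonal entries of $A=f'(0)$ are non-negative. The matrix $q(u)$ is positive semi-definite and continuous in $u$. There are $b_1,\dots,b_n>0$ such that

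$$\Big|\phi\cdot q(u)\phi-\sum_i b_iu_i\phi_i^2\Big|\le C|u|\sum_i u_i\phi_i^2,\qquad u\in\mathcal K,\ \phi\in\mathbb R^n.\tag{1.2}$$

This covers independent Wright–Fisher noises on $[0,1]^n$ and multi-allelic Wright–Fisher noise on the simplex. For these, solutions are constructed as in [Shi] when $f$ points into $\mathcal K$ on the boundary.

Set $\Lambda(\nu)=\nu^2D-c\nu+A$. For real $\nu$, let $\gamma(\nu)$ be the largest real part of an eigenvalue of $\Lambda(\nu)$. It is itself an eigenvalue, and $\gamma$ is strictly convex [Coh].

**Assumption 1.2.** There is a solution $m:\mathbb R\to\mathcal K$ of $Dm''+cm'+f(m)=0$, with a limit at $-\infty$, such that the following hold.

1. *(The front is pushed.)* The function $\gamma$ has two zeros $\lambda_-<\lambda_+$, with $\lambda_+>0$, and $0$ is an algebraically simple eigenvalue of $\Lambda(\lambda_\pm)$. Moreover $e^{\lambda_+x}m(x)\to h\neq0$ as $x\to+\infty$.
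2. *(The front is spectrally stable.)* Let $\mathcal L=D\partial_{xx}+c\partial_x+f'(m)$. For some $\eta\in(\lambda_-\vee0,\lambda_+)$, the spectrum of $\mathcal L$ for the norm $\sup_x(1+e^{\eta x})|\cdot|$ consists of the algebraically simple eigenvalue $0$ and a closed subset of $\{\operatorname{Re}z<0\}$.

**Assumption 1.3.** The initial conditions $u_0^N$ are deterministic and uniformly continuous, and converge uniformly to $m$. They satisfy $|u_0^N(x)|\le Ce^{-\lambda_+x}$ and vanish for $x\ge\lambda_+^{-1}\log N+C$.

Put $p=\lambda_+/\lambda_-$ if $\lambda_->0$, and $p=\infty$ otherwise. The time scale is

$$T=N\ \ (p>2),\qquad T=N/\log N\ \ (p=2),\qquad T=N^{p-1}\ \ (1<p<2).$$

The limits are expressed through the following objects, which are constructed in Section 2. Write $\langle\cdot,\cdot\rangle$ for the $L^2(\mathbb R,\mathbb R^n)$ pairing. Let $\psi$ be the adjoint zero mode, so that $\mathcal L^*\psi=0$ and $\langle\psi,m'\rangle=-1$. Let $k_s(x,z)$ be the kernel of $e^{s\mathcal L}Q$, where $Qg=g+\langle\psi,g\rangle m'$.

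For $p>2$, set $\mathcal C(x)=\int_0^\infty\!\int k_s(x,z)\,q(m(z))\,k_s(x,z)^{\mathsf T}dz\,ds$ and

$$\sigma^2=\langle\psi,q(m)\psi\rangle,\qquad \mu=\frac12\sum_{i,j,k}\int\psi_i\,\partial_j\partial_kf_i(m)\,\mathcal C_{jk}\,dx-\langle\psi',q(m)\psi\rangle-\frac{\sigma^2}2\langle\psi',m'\rangle.\tag{1.3}$$

For $p\le2$, write $\lambda=\lambda_-$, and let $\ell\ge0$ be the unit vector with $\Lambda(\lambda)^{\mathsf T}\ell=0$. There is a real number $\kappa$ such that

$$e^{-\lambda x}\psi(x)\to\kappa\ell\qquad(x\to+\infty).$$

Lemma 2.3 provides a bounded solution $w\ge0$ of

$$Dw''-cw'+A^{\mathsf T}w=\tfrac12bw^2,\qquad e^{-\lambda x}w(x)\to\ell\quad(x\to-\infty),\tag{1.4}$$

where $bw^2=(b_iw_i^2)_i$. Set

$$C_*=\frac12\int h\cdot bw^2\,e^{-\lambda_+x}dx\quad(p<2),\qquad C_*=\frac12\,h\cdot b\ell^2\quad(p=2).$$

For $p<2$, let $S$ be the spectrally positive stable process with $\mathbb E e^{-\theta S_t}=e^{tC_*\theta^p}$, and let $Z$ solve

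$$dZ_t=\lambda\kappa Z_{t-}\,dS_t,\qquad Z_0=1.\tag{1.5}$$

Put $\Xi_t=\lambda^{-1}\log Z_t$ before the first time $t_\dagger$ at which $Z\le0$, and $\Xi_t=-\infty$ from then on. Then $\Xi$ is a Lévy process, possibly killed.

**Theorem 1.4.** *Suppose that Assumptions 1.1–1.3 hold. If $p\le2$, suppose also that $\kappa\ne0$ and $h\cdot\ell>0$. There are continuous adapted processes $\xi^N$ with the following properties. Let $\tau_K=\inf\{t:|\xi_t^N|\ge K\}$. For all $K,t_0>0$,*

$$\sup_{t\le\tau_K\wedge t_0T}\ \sup_{x\ge-N^2}|u_t(x)-m(x-\xi_t^N)|\to0\quad\text{in probability.}\tag{1.6}$$

*Moreover, with $B$ a standard Brownian motion, the following limits hold in distribution.*

1. *If $p>2$, then $\xi^N_{tT}\to\mu t+\sigma B_t$ locally uniformly.*
2. *If $p=2$, then $\xi^N_{tT}\to\sigma_*B_t-\frac12\lambda\sigma_*^2t$ locally uniformly, where $\sigma_*^2=2\kappa^2C_*/\lambda$.*
3. *If $p<2$ and $\kappa>0$, then $t_\dagger=\infty$, and $\xi^N_{tT}\to\Xi_t$ in the Skorokhod $M_1$ topology.*
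4. *If $p<2$ and $\kappa<0$, then for each $K$ the process $\xi^N_{tT\wedge\tau_K}$ converges in the $M_1$ topology to $\Xi$, stopped on leaving $(-K,K)$ and projected onto $[-K,K]$. The exit times converge jointly. In particular, as $N\to\infty$ and then $K\to\infty$, we have $\mathbb P(\xi^N_{\tau_K}=-K)\to1$, and $\tau_K/T$ converges to an exponential variable of rate*

$$\frac{C_*(\lambda|\kappa|)^p}{p\,\Gamma(-p)}.$$

If $A$ is irreducible, then $h\cdot\ell>0$ and the simplicity in Assumption 1.2(1) are automatic. The restriction to $x\ge-N^2$ is needed because the noise may act on the whole infinite wake.

The process $\Xi$ belongs to the Lamperti-stable family [CC]. For $0<s<p$, evaluating a beta integral gives

$$\frac1t\log\mathbb E e^{s\lambda\Xi_t}=C_*(\lambda|\kappa|)^p\times\begin{cases}\Gamma(p-s)/\Gamma(-s),&\kappa>0,\\ \Gamma(1+s)/\Gamma(1+s-p),&\kappa<0.\end{cases}$$

When $n=1$, $\psi$ is a positive multiple of $-m'e^{cx/D}$, so $\kappa>0$. In the parametrisation of [EFHP], $p=1/(\alpha-1)$ for $\alpha>1$. Part 1 is then their theorem, under slightly different hypotheses on $f$ and $u_0^N$. Part 3 has the time scale $N^{(2-\alpha)/(\alpha-1)}$ predicted in [BHK].

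All four cases occur in one family of two-species models. Take $D=I$, $\mathcal K=[0,1]^2$, independent Wright–Fisher noises, and on $\mathcal K$

$$\begin{aligned}f_1(u)&=u_1(1-u_1)\big(2u_1-1+\alpha+\varepsilon(u_2^3-u_1)\big),\\ f_2(u)&=u_2\big(\tfrac19(1-u_1)(3\alpha-1+4u_1)+u_1-u_2^3\big).\end{aligned}\tag{1.7}$$

The second species can spread alone, but spreads faster with the help of the first. It helps the first species if $\varepsilon>0$ and harms it if $\varepsilon<0$.

**Proposition 1.5.** *Let $\alpha\in(1/3,2/3)$, $c=\alpha$, $m_1=1/(1+e^x)$ and $m_2=m_1^{1/3}$. For small $|\varepsilon|$, the front $m=(m_1,m_2)$ of (1.7) satisfies Assumption 1.2, with $p=1/(3\alpha-1)$. When $p\le2$, we have $h\cdot\ell=1$, and $\kappa$ has the sign of $\varepsilon$.*

We do not treat pulled fronts. In case 4 we do not describe the solution after its position has escaped.

### 1.3 Relation to existing literature

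The closest work is [EFHP], which adapts the method of Funaki [Fun]. For systems, phase tracking under a spectral hypothesis was developed by Hamster and Hupkes [HH]; see also [AM] and [vdBH]. These works take a Lipschitz noise coefficient, and the last proves stability for exponentially long times. With square-root noise, rare families at distance of order $\log N$ ahead of the front are large in every norm that has a spectral gap. These families drive cases 3 and 4.

Stable limits in the semi-pushed regime were proved for branching Brownian motions without interaction by Tourniaire [Tou] and by Foutel-Rodier, Schertzer and Tourniaire [FST]. Those papers build on Berestycki, Berestycki and Schweinsberg [BBS]. The idea that rare excursions of the tip make a front jump is due to Brunet, Derrida, Mueller and Munier [BDMM]. Deterministic pushed and locked fronts in systems are studied in [FH] and [AHS].

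Two of our tools come from earlier work. Equation (1.4) is the stationary log-Laplace equation of a superprocess. It is the equation of Hallatschek's tuned model [Hal], which [BHK] use to locate the relevant cut-off. The control of the support by singular test functions goes back to Dawson, Iscoe and Perkins [DIP].

**Overview of the proof.** We subtract from $u$ a stochastic convolution $y$, built from the linearisation at the empty state. Its kernel is positive, whatever the interactions. The remainder solves the deterministic equation with a forcing that decays faster than $y$. The remainder therefore lies in a space with a spectral gap even when $y$ does not.

For $p\le2$, the key point is that a large family spreads over a width $\sqrt{\log N}$ before it reaches the front. It moves the front by a distance of order one while perturbing its shape only slightly, so local stability suffices. The sum of $e^{\lambda\xi}/(\lambda\kappa)$ and the weighted mass still ahead of the front is then almost a martingale.

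We next replace the weight $\ell e^{\lambda x}$ by translates of $w$. This gives one identity, Lemma 3.2, which we use three times: to show that jumps are monotone, to find the critical variance, and to identify the stable process.

## 2 Coordinates along the stable manifold

We write $g_\xi=g(\cdot-\xi)$ for translates of $m$ and $\psi$. Let $\mathcal L_\infty=D\partial_{xx}+c\partial_x+A$, and let $G_t(x-z)$ be the kernel of $e^{t\mathcal L_\infty}$. Inequalities between vectors or matrices are entrywise. The next three lemmas are proved in Section 6.

**Lemma 2.1.** *We have $G_t\ge0$ and, for real $\nu$,*

$$\int|G_t(x)|e^{\nu x}dx+t^{1/2}\sup_x|G_t(x)|e^{\nu x}\le C\,|e^{t\Lambda(\nu)}|.\tag{2.1}$$

*The right-hand side is bounded for $\nu=\lambda_\pm$, and decays exponentially for $\lambda_-<\nu<\lambda_+$. The Green function $\mathcal G=\int_0^\infty G_t\,dt$ satisfies*

$$|\mathcal G(x)|\le C\min(e^{-\lambda_-x},e^{-\lambda_+x}).\tag{2.2}$$

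For a small $\delta>0$, let $\varpi_\nu(x)$ equal $e^{\nu x}$ for $x\ge0$ and $e^{\delta x}$ for $x<0$. Define

$$\|g\|_{\infty,\nu}=\sup_x(1+e^{\nu x})|g(x)|,\qquad\|g\|_{2,\nu}=\|\varpi_\nu g\|_{L^2}.$$

**Lemma 2.2.** *If $\delta$ is small enough, the following hold for every $\eta\in(\lambda_-\vee0,\lambda_+)$. The functions $\psi,\psi',\psi''$ are $O(e^{3\delta x})$ at $-\infty$ and $O(e^{\eta x})$ at $+\infty$. If $p\le2$, then*

$$\psi^{(j)}(x)=\kappa\lambda^j\ell e^{\lambda x}+O(e^{(\lambda-\delta)x}),\qquad x\ge0,\ j=0,1.\tag{2.3}$$

*There is $\omega>0$ such that, for $j\in\{2,\infty\}$,*

$$\|e^{t\mathcal L}Qg\|_{j,\eta}+t^{1/2}\|e^{t\mathcal L}Q(g')\|_{j,\eta}\le Ce^{-\omega t}\|g\|_{j,\eta},\qquad\int_0^\infty\|k_s(\cdot,z)\|_{2,\eta}^2\,ds\le C\varpi_\eta(z)^2.\tag{2.4}$$

**Lemma 2.3.** *Let $p\le2$. Equation (1.4) has a bounded solution with $0\le w\le\ell e^{\lambda x}$. For $x\le0$, the function $\varphi=\ell e^{\lambda x}-w$ is $O(e^{\lambda_+x})$ if $p<2$, and $O((1+|x|)e^{\lambda_+x})$ if $p=2$.*

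We fix two exponents $\beta\le\eta\le2\beta$. If $p>2$, take $\beta=\eta\in(\lambda_-\vee0,\lambda_+/2)$. If $p\le2$, we may assume $\delta<\lambda/4$, and we take

$$\lambda<\eta<\min(\lambda_+,\tfrac32\lambda),\qquad0<\lambda-\beta<\min\big(\delta,\tfrac1{24}(\lambda_+-\lambda)\big).\tag{2.5}$$

Write $dM=N^{-1/2}q(u)^{1/2}d\mathcal W$, and let $M^\circ$ be the restriction of $M$ to $x\ge-N^3$. Choose $V$ so large that $|e^{t\Lambda(\nu)}|e^{-Vt}\le Ce^{-t}$ for $|\nu|\le2\lambda_++2$. Set

$$\mathcal L_0=\mathcal L_\infty-V\mathbf 1_{x<0},\qquad y_t=\int_0^te^{(t-s)\mathcal L_0}\,dM_s^\circ.$$

The kernel of $e^{t\mathcal L_0}$ lies between $0$ and $G_t(x-z)$.

Since $|f(u)|\le C\sum_iu_i$ and $u_0^N$ vanishes far to the right, $\mathbb E|u_t(x)|$ decays faster than any exponential as $x\to+\infty$, for fixed $N$. As $u$ is bounded, so do all its moments. By Kolmogorov's criterion, $y$ and the restriction of $u$ to $x\ge0$ are continuous in time for the weighted norms that we use. We may also test (1.1) against functions that grow exponentially at $+\infty$.

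Let $\bar u$ solve, pathwise,

$$\partial_t\bar u=D\bar u''+c\bar u'+f(\bar u)+F,\qquad F=f(\bar u+y)-f(\bar u)-Ay+V\mathbf 1_{x<0}\,y,\tag{2.6}$$

with $\bar u_0=u_0^N$. Then $\tilde u=\bar u+y$ satisfies

$$d\tilde u=(D\tilde u''+c\tilde u'+f(\tilde u))\,dt+dM^\circ.$$

Define $\xi=\xi^N$ and $r$ by the implicit function theorem, through

$$\bar u=m_\xi+r,\qquad\langle\psi_\xi,r\rangle=0.$$

We freeze $\xi$ if $\|r(\cdot+\xi)\|_{\infty,\eta}$ reaches a small fixed constant. Until then, $\xi$ is continuously differentiable, with derivative $\dot\xi$. Finally, set

$$v=\tilde u-m_\xi=y+r,\qquad\mathcal E_t=\|y_t\|_{2,\beta}^2+\|r_t\|_{2,\eta}^2,\qquad L=\lambda_+^{-1}\log(NT).$$

## 3 Proof of the main result

Fix $K$ and $t_0$. Constants may depend on them, but not on $N$. Let $C_1=1+\sup_{|\xi|\le K}\|m_\xi\|_{\infty,\beta}$. For a small $\varepsilon_1=\varepsilon_1(K)$, define

$$\begin{aligned}\tau_0&=t_0T\wedge\inf\Big\{t:\sup_{x\ge0}e^{\beta x}|u_t(x)|\ge C_1\Big\},\\ \tau&=\tau_0\wedge\tau_K\wedge\inf\{t:\|y_t\|_{\infty,\beta}+\|r_t\|_{\infty,\eta}\ge\varepsilon_1\}.\end{aligned}$$

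We say that an event holds with high probability if its probability tends to one. For processes, $o_P$ and $O_P$ are uniform over $t\le\tau$.

**Proposition 3.1.**

**(a)** *We have $\mathbb E[|u_t(x)|;\,t<\tau_0]\le C(1\wedge e^{-\lambda_+x})$.*

**(b)** *For $R\ge0$ and large $N$, $\ \mathbb P(u_t(x)\ne0\text{ for some }t\le\tau_0,\ x>L+R)\le Ce^{-\lambda_+R}$.*

**(c)** *We have $\|y\|_{\infty,\beta}+\|r\|_{\infty,\eta}+|\dot\xi|=o_P(1)$. With high probability, $\tau=\tau_K\wedge t_0T$ and $|u-\tilde u|\le e^{-\lambda_+(x+N^3/2)}$ up to time $\tau$.*

**(d)** *We have $|\dot\xi|\le C\mathcal E^{1/2}$ up to time $\tau$. The integral $\int_0^\tau\mathcal E_t\,dt$ is $O_P(1)$ if $p>2$, and $o_P(1)$ if $p\le2$.*

**(e)** *Let $p\le2$ and $P_t^+=\int_0^\infty e^{\lambda x}\ell\cdot y_t(x)\,dx$. Then $\|y\|_{\infty,\beta}=O_P(L^{-1/4})$ and $\int_0^\tau(P_t^+)^2dt=O_P(L)$. For any deterministic times $t_N$, $\ P^+_{t_N}\mathbf 1_{t_N\le\tau}\to0$ in probability.*

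Part (c) gives (1.6). It also lets us interchange $u$ and $\tilde u$, or $M$ and $M^\circ$, against test functions that are $O(e^{\delta x})$ at $-\infty$ and $O(e^{\eta x})$ at $+\infty$. The error is $O(e^{-CN^2})$, and we do this without comment.

Write $\mathcal N_\xi(v)=f(m_\xi+v)-f(m_\xi)-f'(m_\xi)v$.

### 3.1 The fully pushed regime

Here $T=N$ and $\beta=\eta$. Let $\hat\xi$ be the point near $\xi$ at which $\hat v=\tilde u-m_{\hat\xi}$ satisfies $\langle\psi_{\hat\xi},\hat v\rangle=0$. Then $|\hat\xi-\xi|\le C|\langle\psi_\xi,v\rangle|$. Hence $\|\hat v\|_{\infty,\eta}=o_P(1)$ and $\|\hat v\|_{2,\eta}^2\le C\mathcal E$.

Applying the Itô–Wentzell formula to the constraint gives

$$\begin{aligned}(1+\langle\psi'_{\hat\xi},\hat v\rangle)\,d\hat\xi={}&\langle\psi_{\hat\xi},dM^\circ\rangle+\langle\psi_{\hat\xi},\mathcal N_{\hat\xi}(\hat v)\rangle\,dt\\&-d\Big[\hat\xi,\int\langle\psi'_{\hat\xi},dM^\circ\rangle\Big]+\tfrac12\big(\langle\psi''_{\hat\xi},\hat v\rangle-\langle\psi',m'\rangle\big)\,d[\hat\xi].\end{aligned}\tag{3.1}$$

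In the brackets we may replace $q(u)$ by $q(m_{\hat\xi})$. On bounded sets of $x$ this follows from (c). The tails are controlled by (a), since $2\eta<\lambda_+$. So the martingale part of $\hat\xi$ has bracket $\sigma^2t/N+o_P(1)$, and the second line of (3.1) contributes the last two terms of $\mu$.

Put $\mathcal B_\xi(v)=\frac12\langle\psi_\xi,f''(m_\xi)(v,v)\rangle$. The cubic remainder in $\mathcal N$ contributes at most $C\sup\|\hat v\|_\infty\int\mathcal E=o_P(1)$. It remains to show that

$$\int_0^t\mathcal B_{\hat\xi_s}(\hat v_s)\,ds=\mu_0t/N+o_P(1),\tag{3.2}$$

where $\mu_0$ is the first term of $\mu$ in (1.3).

Fix $s_0\ge1$. The interval $[0,s_0]$ contributes $o_P(1)$. For $t\ge s_0$, put $x_t=\hat\xi_{(t-s_0)\wedge\tau}$. Let $\mathcal L^{x_t}$ and $Q^{x_t}$ be the translates of $\mathcal L$ and $Q$ by $x_t$, and set

$$Y_t=\int_{t-s_0}^t\mathbf 1_{s<\tau}\,e^{(t-s)\mathcal L^{x_t}}Q^{x_t}\,dM_s^\circ.$$

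For $s\in[t-s_0,t]$ and $t\le\tau$, the quantity $|\hat\xi_s-x_t|$ is $o_P(1)$. It is also at most $C(\mathcal E_s^{1/2}+\mathcal E_{t-s_0}^{1/2}+\int_{t-s_0}^t\mathcal E^{1/2})$. With $\Delta=\hat\xi_t-x_t$, we have in $\|\cdot\|_{2,\eta}$

$$\hat v_t=Q^{x_t}(\tilde u_t-m_{x_t})+O(\Delta^2+|\Delta|\,\|\hat v_t\|_{2,\eta}).$$

Apply Duhamel's formula to $\tilde u-m_{x_t}$ on $[t-s_0,t]$. By (2.4) and the bound $\|\mathcal N(v)\|_{2,\eta}\le C\|v\|_\infty\|v\|_{2,\eta}$,

$$\int_{s_0}^\tau\|\hat v_t-Y_t\|_{2,\eta}^2\,dt\le\big(Ce^{-2\omega s_0}+o_P(1)\big)\int_0^\tau\mathcal E_t\,dt,$$

with $C$ independent of $s_0$. In (3.2) we may therefore replace the integrand by $\mathcal B_{x_s}(Y_s)$, at a cost of $O_P(e^{-\omega s_0})+o_P(1)$.

The variables $N\|Y_t\|_{2,\eta}^2$ are uniformly integrable. Indeed, by (a) and (2.4), the noise from $|z|>z_0$ contributes a mean that tends to zero as $z_0\to\infty$. By the Burkholder–Davis–Gundy inequality, the noise from $|z|\le z_0$ contributes a bounded second moment.

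Truncate $N\mathcal B_{x_t}(Y_t)$ at a large level and subtract its conditional expectation given $\mathcal F_{t-s_0}$. The resulting variables are bounded, and orthogonal at lags larger than $s_0$. Their integral, divided by $N$, therefore tends to zero, uniformly in the upper limit. So we may replace $N\mathcal B_{x_t}(Y_t)$ by its conditional expectation.

This conditional expectation is given by Itô's isometry, in which we again replace $q(u)$ by $q(m_{x_t})$. It equals $\mu_0(s_0)\mathbf 1_{t<\tau}$ up to an $L^1$ error of $o(1)+C\,\mathbb P(t-s_0<\tau\le t)$. Here $\mu_0(s_0)$ is $\mu_0$ with the time integral in $\mathcal C$ stopped at $s_0$. The last error term has integral at most $Cs_0$. Letting $N\to\infty$ and then $s_0\to\infty$ proves (3.2).

By the Dambis–Dubins–Schwarz theorem, $\xi_{tN}=\mu t+\sigma B^N_t+o_P(1)$ up to time $\tau/N$, for Brownian motions $B^N$. Since $K$ is arbitrary, part 1 follows.

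### 3.2 A family of coordinates for $p\le2$

For each $R$,

$$\frac TN\int_0^{L+R}e^{(\nu-\lambda_+)x}dx\quad\text{is bounded if }\nu=2\lambda,\text{ and tends to }0\text{ if }\nu<2\lambda.\tag{3.3}$$

Together with (a) and (b), this controls the brackets below. Define

$$U=\frac{e^{\lambda\xi}}{\lambda\kappa},\qquad P=\langle\ell e^{\lambda x},y\rangle,\qquad H=U+P,\qquad\mathcal M_t=\int_0^t\langle\ell e^{\lambda x},dM\rangle.$$

By (3.3), $[\mathcal M]=O_P(1)$.

Let $\Theta=\langle\psi_\xi,v\rangle=\langle\psi_\xi,y\rangle$. Since $\mathcal L^*\psi=0$ and $\langle\psi,m'\rangle=-1$,

$$d\xi+d\Theta=\langle\psi_\xi,dM^\circ\rangle+\langle\psi_\xi,\mathcal N_\xi(v)\rangle\,dt-\dot\xi\,\langle\psi_\xi',v\rangle\,dt.$$

We have $|\langle\psi_\xi,\mathcal N_\xi(v)\rangle|\le C\mathcal E$. By (2.3) and $\beta>\lambda-\delta$, we also have $\langle\psi'_\xi,v\rangle=\lambda\Theta+O(\mathcal E^{1/2})$. Therefore

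$$d\big(e^{\lambda\xi}(\lambda^{-1}+\Theta)\big)=e^{\lambda\xi}\langle\psi_\xi,dM^\circ\rangle+O(\mathcal E)\,dt.$$

Now replace $e^{\lambda\xi}\psi_\xi$ by $\kappa\ell e^{\lambda x}$. By (2.3), this changes $e^{\lambda\xi}\Theta$ by $O(\|y\|_{\infty,\beta})$. By (3.3), it changes the martingale by $o_P(1)$. We obtain

$$H_t=U_0+\mathcal M_t+o_P(1),\qquad\text{and hence}\qquad P=O_P(1).\tag{3.4}$$

For $a\ge1$, set

$$w^a=e^{\lambda a}w(\cdot-a),\qquad\varphi^a=\ell e^{\lambda x}-w^a,\qquad H^a=U+\langle w^a,y\rangle,\qquad\mathcal M_t^a=\int_0^t\langle w^a,dM\rangle.$$

Put $\varrho_a=e^{-(\lambda_+-\lambda)a}$ if $p<2$, and $\varrho_a=ae^{-\lambda a}$ if $p=2$. Lemma 2.3 gives

$$0\le\varphi^a\le\ell e^{\lambda x},\qquad|\varphi^a(x)|\le C\varrho_a(1+x_-)e^{\lambda_+x},\qquad\mathcal L_\infty^*\varphi^a=-\tfrac12e^{-\lambda a}b(w^a)^2,\tag{3.5}$$

where $x_-=\max(-x,0)$.

**Lemma 3.2.** *Let $a=a_N\to\infty$ be deterministic. Then*

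$$H_t^a=U_0+\mathcal M_t^a+\frac{e^{-\lambda a}}2\int_0^t\langle b(w^a)^2,u_s\rangle\,ds-\varrho_a\int_0^t\big(C_*e^{\lambda_+\xi_s}+o_P(1)\big)ds+o_P(1).\tag{3.6}$$

*Moreover,*

$$[\mathcal M^a]_t=\frac1N\int_0^t\langle b(w^a)^2,u_s\rangle\,ds+o_P(1),\qquad\mathbb E[\mathcal M^a]_\tau\le C\,\frac TN\,e^{\lambda a}\varrho_a.\tag{3.7}$$

*Proof.* We have $|m_\xi|+|r|\le C(1\wedge e^{-\eta x})$ and $\eta>\lambda$. By dominated convergence, $\langle\varphi^a,m_\xi+r\rangle=o_P(1)$, and likewise $\langle\varphi^a,u_0\rangle\to0$. Hence

$$H^a=H-\langle\varphi^a,u\rangle+o_P(1).\tag{3.8}$$

Write $g(u)=f(u)-Au$. By (1.1) and (3.5),

$$d\langle\varphi^a,u\rangle=-\tfrac12e^{-\lambda a}\langle b(w^a)^2,u\rangle\,dt+\langle\varphi^a,g(u)\rangle\,dt+\langle\varphi^a,dM\rangle.$$

Since $|g(\tilde u)-g(m_\xi)|\le C|v|(|m_\xi|+|v|)$, the first two bounds in (3.5) give

$$|\langle\varphi^a,g(\tilde u)-g(m_\xi)\rangle|\le C\varrho_a\|v\|_{\infty,\beta}+C\mathcal E.$$

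The front satisfies $g(m_\xi)=-\mathcal L_\infty m_\xi$. Integrating by parts,

$$\langle\varphi^a,g(m_\xi)\rangle=\tfrac12e^{\lambda a}\int bw^2(z)\cdot m(z+a-\xi)\,dz=\varrho_a\big(C_*+o(1)\big)e^{\lambda_+\xi}.$$

For $p<2$, the last step is dominated convergence. For $p=2$, multiply the integrand by $e^{2\lambda(a-\xi)}$. It is then close to $h\cdot b\ell^2$ away from the ends of $(-a,0)$, and its integral outside that interval is bounded. Combining these formulas with (3.4), (3.8) and (d) proves (3.6).

By (1.2), the error in the first part of (3.7) is at most

$$\frac CN\int_0^\tau\!\!\int(1\wedge e^{-\beta x})e^{2\lambda x}|u_s(x)|\,dx\,ds.$$

This is $o_P(1)$ by (3.3). The second part follows from (a) and $|w^a|\le C\min(e^{\lambda x},e^{\lambda a})$. ∎

Put $a_1=3\log L/(\lambda_+-\lambda)$. Call a time $t$ *good* if $|P_t|\le L^{-1/5}$. Time $0$ is good.

**Lemma 3.3.**

1. *For deterministic $a=a_N\ge a_1$, we have $-o_P(1)\le H^a-U\le P+o_P(1)$. In particular $P\ge-o_P(1)$.*
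2. *With high probability, every subinterval of $[0,\tau]$ of length $L^2$ contains a good time.*
3. *We have $\inf\{U_t-U_s:0\le s\le t\le\tau,\ t-s\le2L^2\}\ge-o_P(1)$.*

*Proof.* The upper bound in part 1 follows from (3.8) and $u\ge0$. For the lower bound, split $\langle w^a,y\rangle$ at $x=a_1$. By (2.5) and (e), the left part is at most

$$Ce^{(\lambda-\beta)a_1}\|y\|_{\infty,\beta}=O_P(L^{1/8-1/4})$$

in absolute value. On the right, write $y=\tilde u-m_\xi-r$. Positivity of $u$ gives the lower bound $-Ce^{-(\eta-\lambda)a_1}-o_P(1)$.

By (e), $P-P^+=O_P(L^{-1/4})$. So the times that are not good have total measure $O_P(L^{7/5})$. This proves part 2.

For part 3, take $a=a_1$. Then $|H^a-U|\le Ce^{(\lambda-\beta)a_1}\|y\|_{\infty,\beta}=o_P(1)$. By (3.7), $\mathcal M^a=o_P(1)$. The first integral in (3.6) is non-decreasing, and $L^2\varrho_{a_1}\to0$. ∎

### 3.3 The critical regime

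Take $a=\lambda^{-1}\log N$. Then $a-L\to\infty$ and $T\varrho_a\to1/\lambda$. For each $R$, Lemma 2.3 gives $\varphi^a\le o(1)\,\ell e^{\lambda x}$ on $x\le L+R$. Also $\langle\ell e^{\lambda x},u\rangle=P+O_P(1)=O_P(1)$.

Using (b), (3.3) and (3.8), we find that $H^a-H$, $\ \mathcal M^a-\mathcal M$ and $[\mathcal M^a]-[\mathcal M]$ are all $o_P(1)$. Subtract (3.4) from (3.6) and use (3.7). This gives

$$[\mathcal M]_t=\frac{2C_*}{\lambda T}\int_0^te^{2\lambda\xi_s}ds+o_P(1).\tag{3.9}$$

Thus $\mathcal M$ and $H$, in the time scale $T$, are tight with continuous limits.

By Lemma 3.3(1), $U\le H+o_P(1)$. Conversely, given $t\le\tau$, choose a good time $s\in[(t-L^2)\vee0,t]$. Then

$$U_t\ge U_s-o_P(1)=H_s-o_P(1)=H_t-o_P(1).$$

It follows that $e^{\lambda\xi}=1+\lambda\kappa\mathcal M+o_P(1)$. By (3.9), any limit $\mathsf Z$ of $e^{\lambda\xi}$ solves $d\mathsf Z=\lambda\sigma_*\mathsf Z\,dB$ up to its exit from $(e^{-\lambda K},e^{\lambda K})$. Taking logarithms and letting $K\to\infty$ proves part 2.

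### 3.4 The semi-pushed regime

For $\theta>0$, put $a(\theta)=\lambda^{-1}\log(N/\theta)$. Then

$$e^{-\lambda a(\theta)}=\theta/N,\qquad T\varrho_{a(\theta)}=\theta^{p-1},\qquad\mathbb E[\mathcal M^{a(\theta)}]_\tau\le C\theta^{p-2}.\tag{3.10}$$

**Tightness.** Let $s\le t\le\tau$ with $t-s>2L^2$. Choose good times $s'\in[s,s+L^2]$ and $t'\in[t-L^2,t]$. Lemma 3.3 and (3.6), with $a=a(\theta)$, give

$$U_t-U_s\ge H^a_{t'}-H^a_{s'}-o_P(1)\ge-2\sup|\mathcal M^a|-C\theta^{p-1}\frac{t-s}T-o_P(1).$$

Shorter intervals are covered by Lemma 3.3(3). Since $p<2$, taking $\theta$ large shows that, for every $\epsilon>0$,

$$\lim_{s_0\to0}\limsup_{N\to\infty}\mathbb P\Big(\inf_{s\le t\le\tau,\ t-s\le s_0T}(U_t-U_s)<-\epsilon\Big)=0.\tag{3.11}$$

Take $K>1$. Let $K'$ be uniform on $[K-1,K]$ and independent of everything else, and add it to $\mathcal F_0$. Put $\tau'=\tau_{K'}\wedge\tau$. On $[-1,t_0+1]$, define

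$$X^N_t=\begin{cases}U_{(t\vee0)T},&tT<\tau',\\ H_{\tau'},&tT\ge\tau'.\end{cases}$$

The final jump of $X^N$ is $P_{\tau'}\ge-o_P(1)$. So $X^N$ satisfies (3.11) in rescaled time, and it is bounded in probability.

The $M_1$ oscillation of a path over a window is at most its largest decrease over that window. Hence $X^N$ is $M_1$-tight [Whi, Section 12.12]. Let $(X,\hat\tau,K')$ be a subsequential limit of $(X^N,\tau'/T,K')$.

**Approximation by $H^a$.** Fix $\theta$ and let $a=a(\theta)$. We claim that, for each $t\in[0,t_0]$,

$$H^a_{tT\wedge\tau'}-X^N_t\to0\quad\text{in probability.}\tag{3.12}$$

If $tT<\tau'$, or if $tT=\tau'=t_0T$, this follows from Lemma 3.3(1) and (e). It remains to compare $H^a$ and $H$ at time $\tau_{K'}$.

By Lemma 2.3, $\varphi^a\le\epsilon(z_0)\ell e^{\lambda x}$ on $x\le a-z_0$, where $\epsilon(z_0)\to0$ as $z_0\to\infty$. So (3.8) gives

$$|H-H^a|\le\epsilon(z_0)\,O_P(1)+J_t+o_P(1),\qquad J_t=\int_{a-z_0}^\infty e^{\lambda x}\ell\cdot u_t(x)\,dx.$$

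By (a) and (3.10), $\mathbb E\int_0^\tau J_t\,dt\le C(\theta,z_0)$. Thus $\{t\le\tau:J_t>\epsilon\}$ has measure $O_P(1)$. Since $\dot\xi=o_P(1)$, the image of this set under $|\xi|$ has measure $o_P(1)$. With high probability $K'$ is not in this image, which proves (3.12).

**Identification of the limit.** Combining (3.6), (3.7) and (3.10),

$$-\theta\mathcal M_t^a-\frac{\theta^2}2[\mathcal M^a]_t=-\theta(H_t^a-U_0)-\frac{C_*\theta^p}T\int_0^te^{\lambda_+\xi_s}ds+o_P(1).$$

The exponential of the left-hand side is a local martingale. By Lemma 3.3(1), with high probability it stays below a deterministic constant up to time $\tau$. Stop it when it reaches this constant, and pass to the limit using (3.12). Since $e^{\lambda_+\xi}=(\lambda\kappa U)^p$, we find that

$$\exp\Big(-\theta\big(X_t-\tfrac1{\lambda\kappa}\big)-C_*\theta^p\int_0^{t\wedge\hat\tau}(\lambda\kappa X_s)^p\,ds\Big)$$

is a bounded martingale for every $\theta>0$. The filtration is the one generated by $K'$, $X_t$ and $t\wedge\hat\tau$. Using negative times also shows that $X$ does not jump at $0$.

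As $X$ is bounded below, analytic continuation extends the martingale property to imaginary $\theta$. By [JS, Theorem II.2.42 and Corollary II.2.48], $X$ is a compensated pure jump process. Its jump intensity, up to time $\hat\tau$, is

$$(\lambda\kappa X_{t-})^p\,\frac{C_*}{\Gamma(-p)}\,\frac{ds}{s^{1+p}},\qquad s>0.$$

By scaling, $\int dX/(\lambda\kappa X_-)$ is a copy of $S$ stopped at $\hat\tau$. Continue it independently after $\hat\tau$. The resulting copy of $S$ is independent of $K'$, and $\lambda\kappa X$ is the solution of (1.5) stopped at $\hat\tau$.

Before $\hat\tau$, we have $|\Xi|\le K'$. If $\hat\tau<t_0$, then $\sup_{s\le\hat\tau}|\Xi_s|\ge K'$. To see this, note that with high probability $U_{\tau'}$ is an endpoint of the permitted interval whenever $\tau'<t_0T$. If it is the upper endpoint, use $H_{\tau'}\ge U_{\tau'}-o_P(1)$. If it is the lower endpoint, use the $M_1$-continuity of the infimum.

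The first passage time of $|\Xi|$ is monotone in the level, so it is almost surely continuous at the independent level $K'$. Hence $\hat\tau$ is the minimum of $t_0$ and this passage time. The law of the limit is now determined, and the whole sequence converges.

Finally, fix $K_1<K-1$. We have $C_*>0$ because $h\cdot\ell>0$, so $\Xi$ has unbounded variation. Thus $0$ is regular for both half-lines [Sato, Theorem 47.1]. Together with quasi-left-continuity, this shows that the exit time and exit side of $(-K_1,K_1)$ are almost surely $M_1$-continuous at the limit path.

These quantities, and the finite-dimensional laws of the stopped and projected process, therefore converge jointly. The stopped process inherits (3.11), which gives $M_1$ convergence. For $\kappa>0$, let $K_1\to\infty$ to obtain part 3. For $\kappa<0$, $t_\dagger$ is the first time at which $S$ has a jump of size at least $1/(\lambda|\kappa|)$. This gives part 4, with the stated rate. ∎

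### Outline of the remainder of the article

Parts (a) and (b) of Proposition 3.1 are proved in Section 4, and parts (c)–(e) in Section 5. Section 6 proves the lemmas of Section 2. Section 7 proves Proposition 1.5.

## 4 The right interface

*Proof of Proposition 3.1(a).* Let $\mathfrak u(t,x)=\mathbb E[|u_t(x)|;\,t<\tau_0]$, and recall that $g(u)=f(u)-Au$. For fixed $(t,x)$, the process

$$s\mapsto G_{t-s}*u_s(x)-\int_0^sG_{t-s'}*g(u_{s'})(x)\,ds'$$

is a martingale. Stop it at $t\wedge\tau_0$. We have $G*u\ge0$, and $|g(u)|\le C(1\wedge e^{-\beta x})|u|$ before $\tau_0$. Therefore

$$\mathfrak u(t,\cdot)\le C|G_t*u_0|+C\int_0^t|G_{t-s}|*\big((1\wedge e^{-\beta\,\cdot})\,\mathfrak u(s,\cdot)\big)\,ds.$$

By (2.1), the first term is at most $Ce^{-\lambda_+x}$.

Suppose that $\mathfrak u\le C(1\wedge e^{-\nu x})$ for all $t$, where $\nu+\beta>\lambda_-$ and $\nu+\beta\ne\lambda_+$. Then (2.2) gives the same bound with $\nu$ replaced by $\min(\nu+\beta,\lambda_+)$. The bound holds for $\nu=\beta$ by the definition of $\tau_0$, and $2\beta>\lambda_-$. Finitely many iterations reach $\lambda_+$, after decreasing the initial $\nu$ slightly if necessary. ∎

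*Proof of Proposition 3.1(b).* Put $x_1=L+R$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $\epsilon\in(0,1)$, set

$$\vartheta(x)=\big(\epsilon+(x_1-x)_+^4\big)^{-1/2},\qquad\phi(x)=C_0N\,\chi(x-x_1)\,\vartheta(x)\,(1,\dots,1).$$

On $x\ge x_1-2$, we have $\vartheta+|\vartheta'|+|\vartheta''|\le C\vartheta^2$, uniformly in $\epsilon$. Before $\tau_0$, $|u|$ is small in this region, so (1.2) gives $\phi\cdot q(u)\phi\ge\frac12\sum_ib_iu_i\phi_i^2$.

The drift of $1-e^{-\langle\phi,u\rangle}$ is

$$e^{-\langle\phi,u\rangle}\int\Big((D\phi''-c\phi')\cdot u+\phi\cdot f(u)-\frac1{2N}\,\phi\cdot q(u)\phi\Big)dx.$$

If $C_0$ is large, the integrand is non-positive on $x\ge x_1-1$. So the drift is at most $CN\int_{x_1-2}^{x_1-1}|u|\,dx$. By (a), the expected time integral of this bound is at most

$$CNTe^{-\lambda_+x_1}=Ce^{-\lambda_+R}.$$

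For large $N$, the process starts from $0$. The maximal inequality gives

$$\mathbb P\Big(\sup_{t\le\tau_0}\big(1-e^{-\langle\phi,u_t\rangle}\big)\ge\tfrac12\Big)\le Ce^{-\lambda_+R}.$$

If $u_t$ is non-zero somewhere on $(x_1,\infty)$, then $\langle\phi,u_t\rangle\to\infty$ as $\epsilon\to0$. The result follows. ∎

## 5 Stability of the invariant manifold

We now prove parts (c)–(e) of Proposition 3.1. By (b), it suffices to prove the estimates on $y$ for each fixed $R$, with $M^\circ$ restricted to $t\le\tau_0$ and $x\le L+R$. We make this restriction in Sections 5.1 and 5.2.

### 5.1 The local part of the noise

Let $G^V_t=e^{-Vt}G_t$ and $\zeta_t=\int_0^tG^V_{t-s}*dM_s^\circ$. Since $\mathcal L_0=\mathcal L_\infty-V+V\mathbf 1_{x\ge0}$,

$$y_t=\zeta_t+V\int_0^tG^V_{t-s}*(\mathbf 1_{x\ge0}\,y_s)\,ds.$$

Put $e_t=\|e^{\beta x}y_t\|_{L^2(0,\infty)}$. By (2.1), the Cauchy–Schwarz inequality and Young's inequality,

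$$\|y_t-\zeta_t\|_{\infty,\beta}+\|y_t-\zeta_t\|_{2,\beta}\le C\int_0^t\big(1+(t-s)^{-1/4}\big)e^{-(t-s)}e_s\,ds.\tag{5.1}$$

We use the following standard consequence of the Burkholder–Davis–Gundy inequality and Kolmogorov's criterion [Wal, Shi]. Let $\zeta'$ be the convolution of $G^V$ with a restriction of $M$ whose covariance density is bounded by a deterministic function $\vartheta(x)^2$. Then, for all integers $i\ge0$, $j$ and $k\ge1$,

$$\mathbb E\sup_{[i,i+1]\times[j,j+1]}|\zeta'|^{2k}\le C_k\sup_z\big(\vartheta(z)\,e^{-(\lambda_++1)|j-z|}\big)^{2k}.\tag{5.2}$$

For $\zeta$, we may take $\vartheta^2=CN^{-1}(1\wedge e^{-\beta z})\mathbf 1_{[-N^3,L+R]}$. In each regime, $e^{\beta L}\le N^{1-3\epsilon}$ for some $\epsilon>0$. A union bound with $k$ large gives

$$\sup_{t\le t_0T}\|\zeta_t\|_{\infty,\beta}\le N^{-\epsilon}\quad\text{with high probability.}\tag{5.3}$$

Next, apply (5.2) to the part of $M$ supported on $x<-N^3$. With high probability, its convolution $\zeta'$ satisfies $|\zeta'_t(x)|\le e^{-\lambda_+(x+N^3)}$ for $t\le t_0T$.

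The function $u-\tilde u-\zeta'$ starts from zero. It solves a heat equation with drift, with forcing bounded by $C(|u-\tilde u|+|\zeta'|)$. Apply Gronwall's lemma in the norm $\sup_xe^{\lambda_+x}|\cdot|$. Since $T\le N$,

$$|u_t(x)-\tilde u_t(x)|\le e^{CN}e^{-\lambda_+(x+N^3)},\qquad t\le t_0T.\tag{5.4}$$

### 5.2 The noise ahead of the front

By Itô's isometry, (a), and the domination of $e^{t\mathcal L_0}$ by $G_t$,

$$\mathbb E e_t^2\le\frac CN\int_{-\infty}^{L+R}\Phi(z)(1\wedge e^{-\lambda_+z})\,dz,\qquad\Phi(z)=\int_0^\infty\!\!\int_0^\infty e^{2\beta x}|G_s(x-z)|^2\,dx\,ds.$$

Using (2.1) with $\nu=\eta$ gives $\Phi(z)\le Ce^{2\eta z}$. If $p\le2$, we also have

$$\Phi(z)\le Cz^{-1/2}e^{2\lambda z},\qquad z\ge1.\tag{5.5}$$

To prove (5.5), split the time integral at $\epsilon z$, with $\epsilon$ small. By (2.1) with $\nu=\beta$, the times $s\le\epsilon z$ contribute at most $Cz^{1/2}e^{(2\beta+C\epsilon)z}$. This is enough, since $\beta<\lambda$.

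For $s>\epsilon z$, bound one factor of $G_s$ by $Cz^{-1/2}e^{-\lambda(x-z)}$, using (2.1). Integrate the other factor in time, using (2.2). The contribution is at most

$$Cz^{-1/2}e^{2\lambda z}\int_0^\infty e^{-2(\lambda-\beta)x}dx,$$

which proves (5.5).

The mean of $\|\zeta_t\|_{2,\beta}^2$ satisfies the same bound as that of $e_t^2$, with $\varpi_\beta^2$ in place of $\Phi$. Using (5.1), we obtain

$$\mathbb E\int_0^{t_0T}\big(e_t^2+\|y_t\|_{2,\beta}^2\big)dt\le\begin{cases}C,&p>2,\\ C_RL^{-1/2},&p\le2.\end{cases}\tag{5.6}$$

By (5.1),

$$\sup_t\|y_t-\zeta_t\|_{\infty,\beta}^2\le C\sup_i\int_i^{i+1}e_t^2\,dt.$$

If $p\le2$, (5.3) and (5.6) therefore give $\sup_t\|y_t\|_{\infty,\beta}=O_P(L^{-1/4})$.

If $p>2$, split the noise at $|z|=z_0$. The outer part contributes to $\mathbb E\int e_t^2\,dt$ an amount that tends to zero as $z_0\to\infty$. The inner part satisfies $\mathbb E e_t^4\le C(z_0)N^{-2}$. A union bound over the $O(N)$ unit time intervals gives $\sup_t\|y_t\|_{\infty,\beta}=o_P(1)$.

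Finally, let $p\le2$. By (2.1), for some $\omega'>0$,

$$\int_0^\infty e^{\lambda x}|G_s(x-z)|\,dx\le C\min\big(e^{\lambda z},\,e^{-\omega's}e^{\eta z}\big).$$

The square of the right-hand side has time integral at most $C(1+z_+)e^{2\lambda z}$. Hence $\mathbb E(P_t^+)^2\le C_RL/T$ for every $t$. This completes the proof of (e).

### 5.3 The remainder

Let $\rho=r(\cdot+\xi)$ and $\tilde F=F(\cdot+\xi)$. By (2.6) and the constraint $\langle\psi,\rho\rangle=0$,

$$\dot\xi=\frac{\langle\psi,\mathcal N_0(\rho)+\tilde F\rangle}{1+\langle\psi',\rho\rangle},\qquad\rho_t=e^{t\mathcal L}\rho_0+\int_0^te^{(t-s)\mathcal L}Q\big(\dot\xi_s\rho_s'+\mathcal N_0(\rho_s)+\tilde F_s\big)ds.\tag{5.7}$$

For $x\ge0$ we have $|F|\le C|y|(|\bar u|+|y|)$, and for $x<0$ we have $|F|\le C|y|$. Thus $|F|\le C(1\wedge e^{-\beta x})|y|$ before $\tau$. Since $\eta\le2\beta$, for $j\in\{2,\infty\}$,

$$\|\tilde F\|_{j,\eta}\le C\|y\|_{j,\beta},\qquad\|\mathcal N_0(\rho)\|_{j,\eta}\le C\varepsilon_1\|\rho\|_{j,\eta},\qquad|\dot\xi|\le C\big(\|y\|_{j,\beta}+\varepsilon_1\|\rho\|_{j,\eta}\big).$$

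In particular, $|\dot\xi|\le C\mathcal E^{1/2}$ and $|\dot\xi|\le C\varepsilon_1$.

Insert these bounds and (2.4) into (5.7). The kernel $(1+t^{-1/2})e^{-\omega t}$ is integrable. For small $\varepsilon_1$, the terms containing $\rho$ can be absorbed on the left, and we obtain

$$\sup_{t\le\tau}\|\rho_t\|_{\infty,\eta}\le C\Big(\|\rho_0\|_{\infty,\eta}+\sup_{t\le\tau}\|y_t\|_{\infty,\beta}\Big),$$

$$\int_0^\tau\|\rho_t\|_{2,\eta}^2\,dt\le C\Big(\|\rho_0\|_{2,\eta}^2+\int_0^\tau\|y_t\|_{2,\beta}^2\,dt\Big).$$

By Assumption 1.3, $\xi_0$ and both norms of $\rho_0$ tend to zero. With Section 5.2, this proves (d) and the first statement of (c).

By (5.4), with high probability neither the threshold $\varepsilon_1$ nor the threshold $C_1$ has been reached at time $\tau$. Hence $\tau=\tau_K\wedge t_0T$, and (c) follows. ∎

## 6 The linearised semigroups

*Proof of Lemma 2.1.* The kernel is non-negative by the Trotter product formula, and $\int G_t(x)e^{\nu x}dx=e^{t\Lambda(\nu)}$. Let $d$ be the smallest diagonal entry of $D$. For real $\nu$ and $k$, the same formula gives the entrywise bound

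$$|e^{t\Lambda(\nu+ik)}|\le e^{-dk^2t}\,e^{t\Lambda(\nu)}.\tag{6.1}$$

Fourier inversion proves (2.1). By Perron–Frobenius theory, $\gamma(\nu)$ is the only eigenvalue of $\Lambda(\nu)$ of maximal real part. Together with Assumption 1.2(1), this gives the stated bounds on $e^{t\Lambda(\nu)}$.

By (6.1), every eigenvalue $z$ of $\Lambda(\nu+ik)$ satisfies

$$\operatorname{Re}z\le\gamma(\nu)-dk^2.\tag{6.2}$$

So the only roots of $\det\Lambda$ with real part in $[\lambda_-,\lambda_+]$ are $\lambda_\pm$. They are simple, since $\gamma'(\lambda_\pm)\ne0$ by convexity.

Now $\mathcal G$ is a fundamental solution of $-\mathcal L_\infty$, and $e^{\eta x}\mathcal G$ is integrable. On each half-line it is therefore a sum of exponential polynomials associated with the roots on one side of $\operatorname{Re}\nu=\eta$. This proves (2.2). ∎

*Proof of Lemma 2.2.* By (6.2), for $\operatorname{Re}z\ge0$ the equation $\det(\Lambda(\nu)-z)=0$ has no root with real part in $(\lambda_-,\lambda_+)$. By Assumption 1.2(2), the essential spectrum of the state $m(-\infty)$ lies strictly in the left half-plane.

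We apply the standard theory of operators with asymptotically constant coefficients [Sat, Hen, KP]. On $\operatorname{Re}z\ge0$, the Fredholm index and the generalised eigenspaces of $\mathcal L-z$ do not depend on $\eta\in(\lambda_-\vee0,\lambda_+)$. They are also the same in $L^2$ and $L^\infty$, and are unchanged by a small exponential weight at $-\infty$. So Assumption 1.2(2) holds for every norm in (2.4).

The null vector $\psi$ of the adjoint lies in the dual of each of these spaces. This gives its bounds, after decreasing $\delta$. At $+\infty$, the coefficients of $\mathcal L^*$ converge exponentially to those of $\mathcal L_\infty^*$. The simple root $\lambda$ is the only root of $\det\Lambda$ with real part near $\lambda$, so the usual asymptotics for linear differential equations give (2.3).

Since $\mathcal L$ is sectorial, $e^{t\mathcal L}Q$ decays exponentially. For $t\le1$, Duhamel's formula around the heat semigroup gives

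$$\|e^{t\mathcal L}(g')\|_{j,\eta}\le Ct^{-1/2}\|g\|_{j,\eta},\qquad\|k_t(\cdot,z)\|_{2,\eta}\le Ct^{-1/4}\varpi_\eta(z).$$

The semigroup property now gives (2.4). ∎

*Proof of Lemma 2.3.* The system (1.4) is cooperative. Write $\mathbf 1=(1,\dots,1)$. For large $C_2$, the entrywise minimum $\overline w=\min(\ell e^{\lambda x},C_2\mathbf 1)$ is a supersolution.

The vector $\mathbf k=C_3(-\Lambda(\eta)^{\mathsf T})^{-1}\mathbf 1$ has positive entries. For large $C_3$, the function $\underline w=(\ell e^{\lambda x}-\mathbf ke^{\eta x})_+$ vanishes for $x\ge0$. It is a subsolution, because $\eta<2\lambda$ gives

$$\mathcal L_\infty^*(\ell e^{\lambda x}-\mathbf ke^{\eta x})=C_3\mathbf 1e^{\eta x}\ge\tfrac12b\ell^2e^{2\lambda x},\qquad x\le0.$$

We have $\underline w\le\overline w$ for large $C_2$. The associated parabolic flow, started from $\overline w$, therefore decreases to a solution $w$ lying between them.

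Thus $0\le\varphi\le\mathbf ke^{\eta x}$ on $\mathbb R$, and $-\mathcal L_\infty^*\varphi=\frac12bw^2$. The homogeneous equation has no non-zero solution that is $O(e^{\eta x})$ on all of $\mathbb R$. Hence

$$\varphi(x)=\tfrac12\int\mathcal G(z-x)^{\mathsf T}\,bw^2(z)\,dz.$$

The stated bounds follow from (2.2) and $|w(z)|^2\le C(1\wedge e^{2\lambda z})$. ∎

## 7 A front with backward jumps

*Proof of Proposition 1.5.* Write $\mathsf g(s)=\frac19(1-s)(3\alpha-1+4s)$. Since $m_1'=-m_1(1-m_1)$, direct differentiation gives

$$m_1''+\alpha m_1'+m_1(1-m_1)(2m_1-1+\alpha)=0,\qquad m_2''+\alpha m_2'+\mathsf g(m_1)m_2=0.$$

So $m$ is a front for every $\varepsilon$. The field $f$ points into $[0,1]^2$ on the boundary.

We have $A=\operatorname{diag}(\alpha-1,\frac13(\alpha-\frac13))$. Hence

$$\gamma(\nu)=(\nu-\tfrac13)(\nu-\alpha+\tfrac13),\qquad\lambda_+=\tfrac13,\qquad\lambda_-=\alpha-\tfrac13,\qquad h=\ell=(0,1).$$

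For $\varepsilon=0$, the operator $\mathcal L$ is triangular. Its diagonal entries are the scalar bistable linearisation $\mathcal L_1$ and

$$\mathcal L_2=\partial_{xx}+\alpha\partial_x+\mathsf g(m_1)-3m_1.$$

The essential spectrum lies in the left half-plane, since $\gamma(\eta)<0$ and $f'(1,1)$ is triangular with negative diagonal.

Eigenfunctions of $\mathcal L_1$ or $\mathcal L_2$ with $\operatorname{Re}z\ge0$ are bounded, and are $O(e^{-x/3})$ at $+\infty$. As $\alpha<2/3$, they belong to $L^2(e^{\alpha x}dx)$, where both operators are self-adjoint. The operator $\mathcal L_1$ has the positive null vector $-m_1'$, so it is non-positive and $0$ is simple. The operator $\mathcal L_2+3m_1$ has the positive null vector $m_2$, so $\mathcal L_2$ has no eigenvalue in $[0,\infty)$.

This proves Assumption 1.2(2) for $\varepsilon=0$. A small bounded perturbation leaves a single simple eigenvalue near $0$, and this eigenvalue is $0$ because $\mathcal Lm'=0$. So the assumption holds for small $|\varepsilon|$. As $\varepsilon\to0$, $\psi_1$ converges to a positive multiple of $-m_1'e^{\alpha x}$, in the dual weighted space.

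It remains to find the sign of $\kappa$. The second component of $\mathcal L^*\psi=0$ reads

$$\mathcal L_2^*\psi_2=-3\varepsilon\,m_1^{5/3}(1-m_1)\,\psi_1.\tag{7.1}$$

Let $\phi$ be the solution of $\mathcal L_2\phi=0$ that decays at $-\infty$ and is positive there. The ratio $\mathsf r=\phi/m_2$ satisfies

$$(m_2^2e^{\alpha x}\mathsf r')'=3m_1m_2^2e^{\alpha x}\mathsf r.$$

So $\mathsf r$ and $m_2^2e^{\alpha x}\mathsf r'$ are positive and increasing. It follows that $\phi>0$ and $\phi\sim C_\phi e^{-\lambda_-x}$ at $+\infty$, with $C_\phi>0$.

Multiply (7.1) by $\phi$ and integrate by parts. Since $\alpha=\lambda_++\lambda_-$, the boundary term at $+\infty$ gives

$$C_\phi(\lambda_+-\lambda_-)\,\kappa=3\varepsilon\int\phi\,m_1^{5/3}(1-m_1)\,\psi_1\,dx.$$

The integral has a positive limit as $\varepsilon\to0$. Hence $\kappa$ has the sign of $\varepsilon$. ∎
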